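\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\px}{\partial_x}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Fifth order KdV equation]{On the fifth order KdV equation: local well-posedness in $H^{-1/4}$ and lack of continuity of the solution map below it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation
\[
\partial_tu+\px^5u+c_1\px u\,\px^2u+c_2u\,\px^3u+c_3u^2\px u=0
\]
is locally well-posed in $H^s(\R)$ for $s\ge-\frac14$ and all real coefficients. The range previously known in this generality was $s\ge2$. We also prove that $-\frac14$ cannot be lowered: for $c_1=3c_2\neq0$, $c_3=0$ and every $s<-\frac14$, the solution map has no continuous extension to $H^s(\R)$, even with values in distributions.
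\end{abstract}
\maketitle

\section{Introduction}

The flow that follows the Korteweg--de Vries (KdV) equation in its integrable hierarchy is
\begin{equation}\label{lax}
\partial_tu+\px^5u-20\px u\,\px^2u-10u\,\px^3u+30u^2\px u=0 .
\end{equation}
Higher order models of water waves contain the same terms with other coefficients, and are in general not integrable. We therefore study
\begin{equation}\label{fifth}
\begin{cases}
\partial_tu+\px^5u+c_1\px u\,\px^2u+c_2u\,\px^3u+c_3u^2\px u=0,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $u:\R\times\R\to\R$ and $c_1,c_2,c_3\in\R$ are arbitrary.

Local well-posedness in $H^s(\R)$ was obtained by Ponce \cite{Ponce} for $s\ge4$ and by Kwon \cite{Kwon} for $s>\frac52$ (with $c_3=0$). Kenig and Pilod \cite{KP} and Guo, Kwak and Kwon \cite{GKK} reached $s\ge2$, which to our knowledge is the best result for general coefficients. Our first result is the following.

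\begin{theorem}\label{lwp}
Let $s\ge-\frac14$, $R>0$ and $T=c(1+R)^{-4}$, where $c>0$ depends on $s$ and the coefficients. If $u_0\in H^\infty$ and $\|u_0\|_{H^{-1/4}}<R$, the smooth solution of \eqref{fifth} exists on $[-T,T]$. The solution map extends uniquely to a continuous map
\[
\{u_0\in H^s(\R):\|u_0\|_{H^{-1/4}}<R\}\longrightarrow C([-T,T],H^s(\R)).
\]
Its values belong to $L^2([-T,T],H^{s+2}_{loc})$ and solve \eqref{fifth} in distributions. If $c_1=2c_2$ and $s\ge0$, then $T$ may be taken arbitrarily large.
\end{theorem}

When $c_2\ne0$, very low frequencies act so strongly on high ones that the solution map is not uniformly continuous \cite{Kwon}, and Picard iteration fails in every $H^s$. Takamori Kato \cite{TK} recovered the iteration by imposing a weight $|\xi|^a$, $a\le-\frac14$, on the low frequencies of the data. In those smaller spaces he reached $s=-\frac14$, and he showed that for generic coefficients the solution map is not $C^3$ below this exponent. Theorem~\ref{lwp} needs no condition at low frequency.

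A failure of smoothness does not rule out well-posedness. Indeed, the integrable equation \eqref{lax} is well-posed in $L^2$ \cite{KV} and even in $H^{-1}$ \cite{BKV}. Our second result shows that for the family \eqref{fifth} the exponent $-\frac14$ is nevertheless the true limit.

\begin{theorem}\label{ill}
Let $c_1=3c_2\ne0$, $c_3=0$, $s<-\frac14$ and $r,T>0$. There exist $u_0$ with $\|u_0\|_{H^s}<r$ and two sequences $(u_n)$, $(v_n)$ of global Schwartz solutions of \eqref{fifth} such that
\[
u_n(0)\to u_0,\qquad v_n(0)\to u_0\qquad\text{in }H^s(\R),
\]
while for some $\zeta\in C_0^\infty(\R)$ and times $T_n\in(0,T)$,
\[
\inf_n\Big|\int\big(u_n(T_n)-v_n(T_n)\big)\zeta\,dx\Big|>0 .
\]
\end{theorem}

Thus \eqref{fifth} is locally well-posed in $H^s$ for all coefficients if and only if $s\ge-\frac14$. The same is true of the subfamily $c_3=0$ studied in \cite{Kwon}. Below $-\frac14$ the answer depends on the coefficients, and we do not determine it for each triple.

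To prove Theorem~\ref{lwp} we subtract the low frequency part of the data and remove its effect by a different gauge on each unit interval of frequencies. Gauges of this kind come from the work of Tao \cite{Tao} and of Ionescu and Kenig \cite{IK} on the Benjamin--Ono equation. Frequency dependent ones were used by Herr, Ionescu, Kenig and Koch \cite{HIKK}. The remainder is estimated in a space with a low frequency weight, in the spirit of \cite{TK}.

For Theorem~\ref{ill} we observe that a wave train of frequency $N$ that is small in $H^s$, $s<-\frac14$, can amplify a perturbation by any fixed power of $N$ in a short time, through the Benjamin--Feir instability \cite{BF}. A four wave interaction then passes the perturbation to a train of much lower frequency, losing only a fixed power of $N$. Chaining these steps carries a discrepancy from infinite frequency to a fixed one. Cascades through lacunary scales were used for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP} and, with successive amplification, by Hou, Qin, Song and Zhang \cite{HQSZ}. We also use high order approximate solutions as in Grenier \cite{Gre}, the exponential weights of Tosio Kato \cite{Kato}, and the modified energy idea of \cite{Kwon}.

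Section~\ref{notation} collects notation and standard facts. Section~\ref{gauge} introduces the gauge and proves the multilinear estimates. Theorem~\ref{lwp} is proved in Section~\ref{lwpproof} and Theorem~\ref{ill} in Section~\ref{illproof}.

\section{Notation and preliminaries}\label{notation}

We write $D=-i\px$, $\|\cdot\|$ for the $L^2_x$ norm and $\|\cdot\|_2$ for the $L^2_{t,x}$ norm. The even cutoff $0\le\chi\le1$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For dyadic $N$, $\Delta_N$ is the sharp projection to $N\le|\xi|<2N$. We also use a smooth partition of unity $P_n=\varphi(D-n)$, $n\in\mathbb Z$, with $\varphi$ even and supported in $[-\frac34,\frac34]$.

We take the following from the smooth theory \cite{Ponce,KP}.
\begin{itemize}
\item[(S)] Data in $H^\infty$ generate a unique solution in $C_tH^\infty$. It continues as long as its $H^4$ norm is bounded, and it depends continuously on the data on compact subintervals of its lifespan.
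\end{itemize}
Schwartz data give Schwartz solutions, by the usual weighted energy estimates. The nonlinearity of \eqref{fifth} is $B(u,u)+\frac{c_3}3\px(u^3)$, where
\[
B(u,v)=\tfrac{c_2}2\px^3(uv)+\tfrac{c_1-3c_2}2\px(u_xv_x).
\]
If $\xi_0+\xi_1+\xi_2=0$, then
\begin{equation}\label{res}
\xi_0^5+\xi_1^5+\xi_2^5=\tfrac52\xi_0\xi_1\xi_2(\xi_0^2+\xi_1^2+\xi_2^2).
\end{equation}

For dyadic $L\ge1$ let $Q_L$ project to modulations $\jb{\tau+\xi^5}\sim L$, and put
\[
\|w\|_Z=\sum_LL^{\frac12}\|Q_Lw\|_2,\quad
\|w\|_{Z'}=\sup_LL^{\frac12}\|Q_Lw\|_2,\quad
\|w\|_Y=\sum_LL^{-\frac12}\|Q_Lw\|_2 .
\]
Then $Z\subset C_tL^2_x$ and $Z\subset Z'\subset L^2_{t,x}\subset Y$. The $Y$ norm is computed by duality with $Z'$. The restriction norms on $I=[-1,1]$ satisfy the standard estimate
\begin{equation}\label{lin}
\|w\|_{Z(I)}\lesssim\|w(0)\|+\|(\partial_t+\px^5)w\|_{Y(I)} .
\end{equation}

\begin{lemma}\label{flat}
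Let $\|w\|_Z,\|w'\|_{Z'}\le1$.

(a) Let $E\subset\R$ have measure $\lesssim K$. Suppose $|\xi^4-\xi'^4|\ge\mathcal V$ whenever $\xi,\xi'$ are frequencies of $w,w'$ with $\xi+\xi'\in E$. Then
$\|1_E(D)(ww')\|_2\lesssim K^{1/2}\jb{K\mathcal V}^{-0.49}$.

(b) If $w,w'$ have frequencies $n+O(1)$ and $f=f(x)$, then
$\|fw\|_2\lesssim\jb n^{-2}\|f\|$ and $\|fw'\|_2\lesssim\jb n^{-1.96}\|f\|$.
\end{lemma}

\begin{proof}
For free waves, the change of variables $(\xi,\xi')\mapsto(\xi+\xi',\xi^5+\xi'^5)$ gives the bound $\mathcal V^{-1/2}$. Both $w$ and $Q_Lw'$ are superpositions of modulated free waves with bounded total mass. Bernstein's inequality gives the alternative bound $(K/L)^{1/2}$ for the contribution of $Q_Lw'$. Summing the smaller of the two bounds over $L$ proves (a). Likewise, Plancherel's theorem in $t$ and Bernstein's inequality give
$\|Q_Lw\|_{L^\infty_xL^2_t}\lesssim\min(L^{1/2}\jb n^{-2},1)\|Q_Lw\|_2$, which implies (b).
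\end{proof}

\section{Gauge transform and multilinear estimates}\label{gauge}

A \emph{packet} at $n\in\mathbb Z$ is a function $v=k*_x(Gw)$, where $k$ and $w$ have frequencies in $[n-\frac78,n+\frac78]$, $\|k\|_{L^1}\lesssim1$, and $G=G(x)$ satisfies
\begin{equation}\label{G}
\|G\|_{L^\infty}\lesssim1,\qquad\|G'\|\lesssim\jb n^{-1},\qquad\|G'\|_{L^\infty}\lesssim\jb n^{-3/2}.
\end{equation}
Its size is $\|w\|_Z$. For a \emph{weak} packet the size is $\|w\|_{Z'}$. A \emph{block} $v_N$ with $N\ge1$ is a sum of packets over $N\le|n|<2N$, and its size is the $\ell^2$ norm of their sizes. A block with $N<1$ is a packet at $0$ with $G=1$ and frequencies $|\xi|\sim N$. In both cases $N^{-1}\px v_N$ is a block of size at most comparable to that of $v_N$. In the next two lemmas $N\gg1$, all blocks have size at most one, and at most one block is weak.

\begin{lemma}\label{prod}
If $K\ll N\sim N'$, then
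\begin{gather*}
\|v_Kv_N\|_2\lesssim\jb K^{1/2}N^{-1.96},\qquad\|v_Nv_{N'}\|_2\lesssim N^{-3/4},\\
\|\Delta_K(v_Nv_{N'})\|_2\lesssim K^{1/2}\jb{N^3K\min(K,1)}^{-0.49}.
\end{gather*}
\end{lemma}

\begin{proof}
Consider two packets at $n,m$. Since \eqref{G} is translation invariant, Minkowski's inequality removes the convolutions. If $||n|-|m||\ge2$, Lemma~\ref{flat}(a) bounds the product by $c_{nm}=|n^4-m^4|^{-0.49}$. If $||n|-|m||\lesssim1$, we may assume $|n+m|\lesssim1$, because $|ww'|=|w\overline{w'}|$. At output frequency $K\lesssim1$ we then have $\mathcal V\sim N^3K$, and summing in $K$ gives $c_{nm}=N^{-3/4}$.

Products with different $n+m$ are almost orthogonal. By Cauchy--Schwarz, a product of blocks is therefore bounded by $\sup_j(\sum_{n+m=j}c_{nm}^2)^{1/2}$. This gives the first two estimates. For the third with $K\gg1$, only $O(K)$ values of $j$ contribute, and $c_{nm}\lesssim(N^3K)^{-0.49}$. For $K\le N^{-3/2}$ it is Bernstein's inequality. For $N^{-3/2}\le K\lesssim1$, let $G$ be the product of the two multipliers and let $F=ww'$. Then
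\[
\|\Delta_K(GF)\|_2\lesssim\sum_{K'\gtrsim K}\|\Delta_{K'}F\|_2+K^{-1}\|G'\|_{L^\infty}\|F\|_2 .
\]
Lemma~\ref{flat}(a) handles the sum, and the last term is $O(K^{-1}N^{-9/4})=O((N^3K)^{-1/2})$.
\end{proof}

\begin{lemma}\label{tri}
Let $K\lesssim N\sim N'$ and $\Lambda=|\iint v_Kv_Nv_{N'}|$. Then
\[
\Lambda\lesssim
\begin{cases}
N^{-13/4},&K\sim N,\\
N^{-3.46}K^{-1/2},&1\le K\ll N,\\
N^{-2}\jb{N^3K^2}^{-0.49},&N^{-7/4}\le K<1,\\
N^{-1.96},&K<N^{-7/4}.
\end{cases}
\]
If $v_K$ is replaced by $\Delta_Kf(x)$ and $N^{-7/4}\lesssim K\lesssim1$, then $\Lambda\lesssim N^{-3.96}K^{-1/2}\|f\|$.
\end{lemma}

\begin{proof}
The fourth case follows from the first estimate of Lemma~\ref{prod}. Otherwise let $L=cN^4K\gtrsim N^{9/4}$ with $c$ small. Split each packet as $v^<+v^>$, where
\[
v^<=k*\big(\chi(\jb n^4D/L)G\cdot Q_{\le L}w\big).
\]
This is again a packet, and its modulation is $O(L)$. By \eqref{G} and Lemma~\ref{flat}(b), a packet of size one satisfies
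\[
\|v^>\|_2\lesssim L^{-1/2}+\frac{\jb n^4}L\jb n^{-1}\jb n^{-1.96}\lesssim L^{-1/2}.
\]
By \eqref{res}, the product of the three parts $v^<$ has integral zero. So $\Lambda$ is at most $CL^{-1/2}$ times the $L^2$ norm of a product of two blocks, projected to the frequencies of the third. Lemma~\ref{prod} gives the stated bounds. The function $\Delta_Kf$ has modulation $O(1)$ and need not be split, so the last assertion follows from Lemma~\ref{flat}(b).
\end{proof}

We now define the gauge. Fix a real function $\ell(x)$ with frequencies in $[-\frac34,\frac34]$ and $\|\ell\|\le\delta\ll1$. For $n\ne0$ set
\[
\ell_n=\chi(|n|^{7/4}D)\ell,\qquad
e_n=\exp\Big(-\frac{ic_2}{5n}\int_0^x\ell_n\Big),\qquad g_n=\chi(16D)e_n .
\]
Bernstein's inequality gives $\|e_n'\|_{L^\infty}\lesssim\delta|n|^{-15/8}$ and $\|e_n''\|\lesssim\delta|n|^{-11/4}$. These quantities also bound $\|g_n-e_n\|_{L^\infty}$ and $\|g_n'-e_n'\|$, respectively. Hence $g_n$ and $1/g_n$ satisfy \eqref{G}, and
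\begin{equation}\label{gn}
\|\px^jg_n\|\lesssim\delta|n|^{-1}\quad(j\ge1),\qquad
\Big\|g_n'+\frac{ic_2}{5n}\ell_ng_n\Big\|\lesssim\delta n^{-2}.
\end{equation}
Let $\omega_s(\xi)=|\xi|^{-2/3}$ for $|\xi|\le1$ and $\omega_s(\xi)=|\xi|^s$ otherwise. Put $\|f\|_{\cH^s}=\|\omega_s(D)f\|$ and
\[
\|v\|_{X^s}^2=\sum_{N<1}N^{-4/3}\|\Delta_NP_0v\|_{Z(I)}^2+\sum_{n\ne0}|n|^{2s}\|g_nP_nv\|_{Z(I)}^2 .
\]
Define $Y^s$ in the same way from $Y(I)$, and write $X=X^{-1/4}$. We have $X^s\subset C(I,\cH^s)$. On $I$, the function $P_nv$ is a packet with $G=1/g_n$. The $Y^s$ norm is computed by testing against weak blocks.

\begin{proposition}\label{multi}
Let $s\ge-\frac14$ and let $\delta=\delta(s)$ be small. For functions in $X^s$,
\begin{align}
\|B(v_1,v_2)\|_{Y^s}&\lesssim\|v_1\|_{X^s}\|v_2\|_X+\|v_1\|_X\|v_2\|_{X^s},\label{bil}\\
\|\px(v_1v_2v_3)\|_{Y^s}&\lesssim\sum_i\|v_i\|_{X^s}\prod_{j\ne i}\|v_j\|_X,\label{cub}\\
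\|v\|_{X^s}&\lesssim\|v(0)\|_{\cH^s}+\|(\partial_t+\px^5)v+2B(\ell,v)\|_{Y^s}.\label{linl}
\end{align}
In \eqref{cub} any factor may be replaced by $\ell$, and its norms by $\|\ell\|$.
\end{proposition}

\begin{proof}
If all frequencies are bounded, we use Bernstein's inequality, and the outer derivative absorbs the weight $|\xi|^{-2/3}$. So let the largest frequency be $N\gg1$.

For \eqref{bil}, let $K$ be the smallest of the three frequencies. The dyadic constant is $N^3\Lambda/\omega_{-1/4}(K)$ if $K$ belongs to an input, and $\omega_s(K)KN^{9/4-s}\Lambda$ if it belongs to the output. With $y=N^3K^2$, Lemma~\ref{tri} bounds these as follows.
\[
\begin{array}{c|c|c}
&\text{input}&\text{output}\\\hline
K\sim N&1&1\\
1\le K\ll N&N^{-0.46}K^{-1/4}&N^{-0.71}(K/N)^{s+1/2}\\
N^{-7/4}\le K<1&y^{1/3}\jb y^{-0.49}&y^{1/6}\jb y^{-0.49}\\
K<N^{-7/4}&N^{1.04}K^{2/3}&N^{0.54}K^{1/3}
\end{array}
\]
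Both columns are summable in $K$, uniformly in $N$. We sum in $N$ by Cauchy--Schwarz.

For \eqref{cub}, treat $P_0v_j$ and $\chi(t)\ell$ as single packets at $0$. The derivative and the weights cost at most $N^{3/2}$. Group the four factors in two pairs, each containing a frequency $\sim N$. Lemma~\ref{prod} bounds the integral by $N^{-3/2}$ if all frequencies are comparable, and by $N^{-3/4-1.46}$ otherwise. Both cases can be summed.

For \eqref{linl} we apply \eqref{lin} to $g_nP_nv$. By Lemma~\ref{flat}(b), a term $f(x)\px^jP_mv$ with $m=n+O(1)$ and $\|f\|\lesssim\delta|n|^{2-j}$ is bounded in $L^2_{t,x}$ by $C\delta\|g_mP_mv\|_{Z(I)}$. It can be absorbed on the left. Modulo such terms,
\[
2P_nB(\ell,v)\equiv c_2P_n\sum_m(im)^3\ell P_mv .
\]
We may replace $\ell$ by $\ell_m$ here. Indeed, by the last part of Lemma~\ref{tri} the error has constant $\delta\sum_{K\gtrsim|n|^{-7/4}}|n|^{-0.96}K^{-1/2}\lesssim\delta$ in $Y$. Next, $\|\ell_m-\ell_n\|\lesssim\delta/|n|$, and the commutator $[P_n,\ell_n]$ is controlled by $\|\ell_n'\|\lesssim\delta|n|^{-7/4}$. Hence $2P_nB(\ell,v)\equiv-ic_2n^3\ell_nP_nv$. On the other hand, \eqref{gn} gives
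\[
[\px^5,g_n]P_nv\equiv5n^4g_n'P_nv\equiv-ic_2n^3\ell_ng_nP_nv .
\]
Thus $(\partial_t+\px^5)(g_nP_nv)\equiv g_nP_n\big((\partial_t+\px^5)v+2B(\ell,v)\big)$, and \eqref{linl} follows.
\end{proof}

\section{Proof of Theorem~\ref{lwp}}\label{lwpproof}

\subsection{A priori bound}

\begin{proposition}\label{apriori}
Let $s\ge-\frac14$, let $\delta=\delta(s)$ be small, and let $\ell$ be as above. If $v_0\in H^\infty$ and $\|v_0\|_{\cH^{-1/4}}\le\delta$, then the solution $\ell+v$ with data $\ell+v_0$ exists on $I$, and
$\|v\|_{X^s}\lesssim\|v_0\|_{\cH^s}+\|\ell\|$. Two such solutions with the same $\ell$ satisfy
\begin{equation}\label{diff}
\|v-v'\|_{X^s}\lesssim\|v_0-v_0'\|_{\cH^s}+(\|v_0\|_{\cH^s}+\|v_0'\|_{\cH^s})\|v_0-v_0'\|_{\cH^{-1/4}} .
\end{equation}
\end{proposition}

\begin{proof}
The equation for $v$ is
\[
(\partial_t+\px^5)v+2B(\ell,v)=-\px^5\ell-B(\ell,\ell)-B(v,v)-\tfrac{c_3}3\px\big((\ell+v)^3\big).
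\]
Suppose that the solution exists on $I$. Since $\partial_tv$ is the derivative of an $H^\infty$ function, \eqref{lin} shows that every $X^s$ norm of $v$ is finite. Proposition~\ref{multi} gives
\begin{equation}\label{boot}
\|v\|_{X^s}\lesssim\|v_0\|_{\cH^s}+\|\ell\|+(\delta+\|v\|_X+\|v\|_X^2)\|v\|_{X^s}.
\end{equation}
Now consider the data $\ell+\theta v_0$ for $0\le\theta\le1$. For $\theta=0$ the solution exists on $I$ and $\|v\|_X$ is small, by (S) at the zero solution. As long as the solution exists on $I$, the norm $\|v\|_X$ is continuous in $\theta$. So \eqref{boot} with $s=-\frac14$ keeps it $O(\delta)$. Then \eqref{boot} with $s=4$ and (S) allow us to reach $\theta=1$, and \eqref{boot} gives the first bound. For \eqref{diff}, apply Proposition~\ref{multi} to the difference of the equations, first with exponent $-\frac14$ and then with exponent $s$.
\end{proof}

\subsection{Strong convergence and continuous dependence}
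The equation is invariant under $u\mapsto\lambda^2u(\lambda^5t,\lambda x)$. For $\lambda\le1$ this multiplies the $H^{-1/4}$ norm of the data by at most $\lambda^{5/4}$. So we may assume $T=1$ and $\|u_0\|_{H^{-1/4}}\ll\delta$. Take $\ell=P_0u_0$. Proposition~\ref{apriori} gives existence on $I$ for smooth data.

For $u_0\in H^s$ and $M\ge1$, let $u^M$ be the solution with data $\chi(D/M)u_0$. All these data have the same $\ell$. By \eqref{diff}, for $M'\ge M$,
\[
\|u^{M'}-u^M\|_{X^s}\lesssim(1+\|u_0\|_{H^s})\|1_{|D|\ge M}u_0\|_{H^s}.
\]
Hence $u^M$ converges in $C(I,H^s)$, uniformly for $u_0$ in compact sets. Each map $u_0\mapsto u^M$ is continuous by (S), so the limit map is continuous. By \eqref{diff} it agrees with the smooth solution map on $H^\infty$.

If $\widehat f\in C_0^\infty$, then Lemma~\ref{flat}(b) and orthogonality give $\|fv\|_{L^2_IH^{s+2}}\lesssim_f\|v\|_{X^s}$. So $u^M$ also converges in $L^2_IH^{s+2}_{loc}$, and by interpolation in $L^3_IH^1_{loc}$. We can therefore pass to the limit in the equation. Finally, $\|u(t)\|$ is conserved when $c_1=2c_2$, so for $s\ge0$ the local result can be iterated with a fixed time step. \qed

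\section{The lack of continuity of the solution map}\label{illproof}

\subsection{Preliminaries}
We may assume $-1\le s<-\frac14$. Multiplying $u$ by a constant, we may also assume $c_2=2$. For $u=\phi_x$ the equation becomes
\begin{equation}\label{pot}
\cR(\phi):=\partial_t\phi+\px^5\phi+\px^2(\phi_x^2)=0 .
\end{equation}
It conserves $\|\phi\|$ and $\int\phi_{xx}^2-\frac23\phi_x^3$, so that $\|\phi_{xx}(t)\|\lesssim\|\phi_{xx}(0)\|+\|\phi(0)\|^5$. By Theorem~\ref{lwp}, Schwartz data give global solutions. From now on a \emph{solution} is a real Schwartz solution of \eqref{pot}.

We choose a large absolute constant $\gamma$, then an integer $j_0=j_0(\gamma)$, then a large $A=A(\gamma,s)$. Finally $N$ is large depending on all of these. Put
\begin{gather*}
N_-=N^{1/A},\quad N_+=N^A,\quad K=N_-^{200},\quad R=K^5,\quad\tau=K^{20j_0}N^{-5/2},\\
\ep=K^{1/2}N^{-5/2},\quad\lambda=\tfrac8{15}K,\quad\sigma_*=N^{-\gamma},\quad\Gamma=\gamma+\tfrac{51}2 .
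\end{gather*}
Define $t_0$ by $\sigma_*e^{-\lambda t_0}=N_+^{-\Gamma}$, so that $t_0\lesssim_AK^{-1}\log N$.

In $N^C$ the exponent is absolute, and in particular independent of $\gamma$. We write $X\lessapprox Y$ if $X\lesssim_AK^{C(\gamma)}Y$. By the choice of $A$, this loss is as small a power of $N$ as we wish. A function is \emph{negligible} if it is $O(N^{-k})$ for every $k$, together with its derivatives and moments. Note that a gain of every power of $K^{-1}$ is enough for this. We fix a smooth $\varrho$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Call a pair $(F,E)$ \emph{$N$-admissible} if
\[
F=\chi(D/N^2)f_1,\qquad E=\big(\chi(D/N^2)-\chi(N^2D)\big)f_2,
\]
where $f_1,f_2$ are real, supported in $|x|\le N^5$, and of $L^2$ norm at most $1$. For $j=0,1$, let $\mathcal B_N^j(F,E)$ be the set of real Schwartz functions $f$ with
\[
\|f-F-jN_+^{-\Gamma}E\|_{H^2}\le N_+^{-\Gamma-1/10}.
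\]
The next proposition is one step of the cascade.

\begin{proposition}\label{step}
Let $(F,E)$ be $N_-$-admissible with $\|F\|\le\frac12$. There is an $N$-admissible pair $(F_+,E_+)$ with $\|F_+-F\|_{H^{s+1}}\le K^{-1/2}$ and the following property. For $j=0,1$ and every solution with $\phi(-t_0)\in\mathcal B_N^j(F_+,E_+)$, there is a solution with $\phi^-(\tau)\in\mathcal B_{N_-}^j(F,E)$ such that
\[
\|\phi(t)-\phi^-(t)\|_{L^2(x\le1)}\le e^{-K},\qquad\tau\le t\le2 .
\]
\end{proposition}

\begin{proof}[Proposition~\ref{step} implies Theorem~\ref{ill}]
Let $N_n=N_0^{A^n}$ and $K_n=N_{n-1}^{200}$, with $N_0$ large. Take a real $\zeta\in C_0^\infty(-1,1)$ with $\|\zeta'\|=1$. Let $(F_0,E_0)$ be the $N_0$-admissible pair with $f_1=0$ and $f_2=\zeta'$, so that $\int E_0\zeta'\ge\frac12$. The proposition produces $N_n$-admissible pairs $(F_n,E_n)$. The sequence $F_n$ converges in $H^{s+1}$ to a limit of norm at most $\sum K_n^{-1/2}$, which is small.

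Let $\phi_n^j$ be the solution with data $F_n+jN_{n+1}^{-\Gamma}E_n$ at time $0$. Both sequences of data have the same limit. Let $T_n$ be the sum of the durations $t_0+\tau$ of the first $n$ steps, so that $T_n\le\sum K_k^{-1/2}<\min(T,1)$. Applying the proposition $n$ times, we obtain
\[
\int(\phi_n^1-\phi_n^0)(T_n)\,\zeta'\ge N_1^{-\Gamma}\big(\tfrac12-2N_1^{-1/10}\big)-2\sum_{k\ge1}e^{-K_k}>0 .
\]
The right side does not depend on $n$. Take $u_n=\px\phi_n^0$ and $v_n=\px\phi_n^1$.
\end{proof}

We need two estimates for the difference $z=\phi^{(1)}-\phi^{(2)}$ of two solutions. The first expresses that waves travel to the right.

\begin{lemma}\label{right}
If $\beta\ge1$ and $\sup_t\|\px\phi^{(i)}\|\le\beta^{3/2}$, then
$\|e^{-\beta x}z(t)\|\le e^{C\beta^5t}\|e^{-\beta x}z(0)\|$ for $t\ge0$.
\end{lemma}

\begin{proof}
Let $G=\px(\phi^{(1)}+\phi^{(2)})$. The function $w=e^{-\beta x}z$ solves
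\[
\partial_tw+(\px+\beta)^5w+(\px+\beta)^2\big(G(\px+\beta)w\big)=0 .
\]
We have $\re(i\xi+\beta)^5\ge\beta\xi^4-C\beta^5$. The last term, paired with $w$, is at most
$C\beta^{3/2}\|w\|^{1/4}(\|w_{xx}\|+\beta^2\|w\|)^{7/4}$. Young's inequality gives $\frac d{dt}\|w\|^2\lesssim\beta^5\|w\|^2$.

To see that the weighted norms are finite, first estimate $\int Wz^2$ with $W=(\epsilon+e^{2\beta x})^{-1}(\pi-\arctan x)$. Since $G$ is Schwartz, all derivatives of $W$ and all products $W\px^jG$ are $O(|W'|)$. So the good term $5\int W'z_{xx}^2$ gives a Gronwall inequality that is uniform as $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{lip}
Suppose $\|\phi^{(i)}(0)\|_{H^{3/4}}\lessapprox1$ and $\|\phi^{(i)}(0)\|_{H^2}\lessapprox N^{5/4}$. For $0\le t\le2N^{-2}$,
\[
\|z(t)\|_{H^2}\lessapprox\|z(0)\|_{H^2}+N^{5/4}\|z(0)\|_{H^{3/4}},\qquad
\|\phi^{(i)}(t)\|_{H^8}\lessapprox\|\phi^{(i)}(0)\|_{H^8}.
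\]
\end{lemma}

\begin{proof}
Note that $\|f_x\|_{\cH^k}\lesssim\|f\|_{H^{k+1}}$. After rescaling by a power of $K^{-1}$, Proposition~\ref{apriori} applies with $\ell=0$ and exponents $1$ and $7$. This bounds $z_x$ and $\px\phi^{(i)}$. The low frequencies of $\phi^{(i)}$ are controlled by conservation. Those of $z$ are controlled by
$\|\partial_tP_0z\|\lesssim(1+\|\px\phi^{(1)}\|+\|\px\phi^{(2)}\|)\|z_x\|$.
\end{proof}

\subsection{The approximate solution: an unstable wave train}
Set
\[
\theta=Nx-N^5t,\qquad y=\frac{\ep N}K(x-5N^4t),\qquad\kappa=\sqrt{4/75},\qquad\Omega=5\kappa\ep N^5 .
\]
Let $a(y)=\chi(y)$ and $b(y)=\chi(4y)$. We call $f(t,x)$ \emph{slow of size $\rho$} if, for all $j,k$,
\[
|\px^j\partial_t^kf|\le C_{jk}(\log N)^{C_{jk}}\rho\,(\ep N/K)^j(\ep N^5/K)^k .
\]

\begin{lemma}\label{train}
Fix $k_0$. On $-t_0\le t\le N^{-2}$ there are real functions, given by finite sums
\[
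\Phi=\sum_n\Phi_ne^{in\theta},\qquad\Xi=2e^{\lambda t}\re\Big(e^{i\kappa Ky}\sum_n\Xi_ne^{in\theta}\Big),
\]
with the following properties.
\begin{enumerate}
\item The residuals $\cR(\Phi)$ and $d\cR(\Phi)\Xi$ have the same forms, with amplitudes that are slow of size $N^{-k_0}$.
\item For $n\ne\pm1$, the amplitudes $\Phi_n,\Xi_n$ are slow of size $\ep^2N$. Up to slow errors of size $\ep N/K$,
\[
i\Phi_1=\ep Nae^{i\lambda a^2t},\qquad i\Xi_1=\ep Nbe^{i\lambda t},\qquad\Xi_{-1}=\ep Nbe^{-i\lambda t}.
\]
\item The amplitude $\Phi_0$ vanishes for $|x|\ge N^4$ and at $t=\tau$. All other amplitudes are supported in $|y|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that the carrier frequency is $1$. Put $h=1/K$, $\alpha=\frac8{15}=10\kappa^2$ and $T=\ep^2t$, so that $|T|\lesssim\log N$. On a slow amplitude of $e^{in\theta}$, the operator $\partial_t+\px^5$ acts as
\[
\partial_t+O(\ep^5),\qquad\ep^2\partial_T+O(h^2\ep^2),\qquad i(n^5-n)+O(h\ep)
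\]
for $n=0$, $|n|=1$ and $|n|\ge2$, respectively. Here $\partial_T$ is taken at fixed $y$. Say that a residual has order $\rho$ if its amplitudes in these three ranges have sizes $\rho\ep^4$, $\rho\ep^3$ and $\rho\ep^2$.

Write $u_n=in\Phi_n$. The leading equations are $30iu_2=8iu_1^2$ and $\ep^2\partial_Tu_1=2iu_2\bar u_1$. So $u_1=\ep ae^{i\alpha a^2T}$ and $u_2=\frac4{15}u_1^2$ leave a residual of order $h^2$.

Suppose the residual has order $\rho$. Remove its modes $|n|\ge2$ by division, and its zero mode by integrating in time from (the rescaled) $\tau$. These corrections have size $\rho\ep^2$, and the modes $\pm1$ of the residual still have size $\rho\ep^3$. To remove those, add $ce^{i\alpha a^2T}$ to $u_1$ and $\alpha u_1ce^{i\alpha a^2T}$ to $u_2$. This requires solving
\[
\partial_Tc=2i\alpha a^2\re c+f
\]
with $f$ slow of size $\rho\ep$. The system is nilpotent, so $c$ is slow of size $\rho\ep$. The new residual has order $h^2\rho$, and finitely many steps produce $\Phi$.

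The amplitudes of $\Xi$ will be supported in $\operatorname{supp}b$, where $a=1$. Because of the extra factor $e^{\alpha T+i\kappa Ky}$, the three operators become
\[
-5i\kappa\ep+O(h\ep),\qquad\ep^2(\partial_T+\alpha\pm i\alpha)+O(h\ep^2),\qquad i(n^5-n)+O(\ep).
\]
Now let order $\rho$ mean sizes $\rho\ep^3$, $\rho\ep^3$ and $\rho\ep^2$. All modes $n\ne\pm1$ are removed by division. Write $\pm i\Xi_{\pm1}=e^{\pm i\alpha T}p_\pm$ and eliminate the modes $\pm2$ as before. This leaves
\[
\partial_Tp_+=-\alpha p_++i\alpha p_-+f_+,\qquad\partial_Tp_-=-\alpha p_--i\alpha p_++f_- .
\]
The stationary solution $(p_+,p_-)=\ep b\,(1,-i)$ of the homogeneous system leaves a residual of order $h$. The eigenvalues are $0$ and $-2\alpha$, so solving forward in $T$ loses only logarithms. Each correction therefore gains a factor $h$.
\end{proof}

\subsection{The approximate solution: transfer to low frequency}
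The train crosses the support of $F$ near $t=0$. We arrange that the perturbation $\sigma\Xi$ then leaves a multiple of $E$ behind. Take $k_0=2A\Gamma$ in Lemma~\ref{train}.

\begin{lemma}\label{transfer}
Let $(F,E)$ be $N_-$-admissible and let $\sigma\in\{0,\sigma_*\}$. There is a real Schwartz function $\Psi$ on $|t|\le\tau$ such that $\phi_{ap}=\Phi+\sigma\Xi+\Psi$ has the following properties.
\begin{enumerate}
\item $\|\phi_{ap}\|_{H^k}\lessapprox N^{k-3/4}$ for $\frac34\le k\le8$.
\item $\cR(\phi_{ap})=r_1+r_2$, where $\|r_1\|_{H^2}\le\sigma_*^2N^C$, the function $r_2$ is supported in $x\ge R$, and $\|r_2\|_{H^k}\lessapprox N^{k+1/4}$ for $0\le k\le2$.
\item At $t=\pm\tau$ we have $\|\Psi-F\|_{H^{10}}\le N^{-2}$ and $\|\jb{x/N^{1/2}}^m\px^j\Psi\|\lessapprox_{j,m}N^{2j/3}$. The dependence of $\Psi(-\tau)$ on $\sigma$ is negligible.
\item $\|\varrho(8x/R)\phi_{ap}(\tau)-F-\sigma N^{-51/2}E\|_{H^2}\lessapprox N^{-\Gamma-1/8}$.
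\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=\px(\Phi+\sigma\Xi)=\sum V_ne^{in\theta}$. Then
\[
|V_0|\lessapprox N^{-11/2},\qquad|V_{\pm1}|\lessapprox N^{-1/2},\qquad|V_n|\lessapprox N^{-3}\quad(|n|\ge2).
\]
On these amplitudes $\px$ costs $\ep N$ and $\partial_t$ costs $\Omega$. Put $S=K/(\ep N^5)$ and $\nu=N^{5/8}$, so that $\tau\nu^4\lessapprox1$. For $|t|\ge S$, the strip $|y|\le2$ does not meet $|x|\le N$. Until Step 6 we regard $\sigma$ as a formal variable, and a dot denotes the coefficient of $\sigma$.

\smallskip
\emph{Step 1: auxiliary waves.} Define
\[
\fm(t)=\tfrac85N^{-2}|V_1(t,0)|^2,\qquad\vartheta(t)=\int_{-\tau}^t\dot\fm .
\]
By Lemma~\ref{train}, $\dot\fm=\re(e^{-i\Omega t}c(t))$, where $c$ is slow, supported in $|t|\le S/2$, and
\[
c=\tfrac{16}5(1-i)KN^{-3}\big(b(5t/S)+O(K^{-1/2})\big).
\]
Since $\Omega S\sim K$, the function $\vartheta$ is negligible for $|t|\ge S/2$, and we discard this tail. Also $|\vartheta|\lessapprox N^{-11/2}$. The transform $\widehat\vartheta(\omega)=\int e^{-i\omega t}\vartheta\,dt$ is negligible unless $||\omega|-\Omega|\le\Omega/2$. Its modulus is $\sim KN^{-8}$ when $||\omega|-\Omega|\le K^{-2}\Omega$.

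Cover $[N_-^{-2},2N_-^2]$ by a geometric progression $k_l$ of ratio $1+K^{-2}$. Split $E=\sum E_l$ smoothly, with $k_{l-1}\le|\xi|\le k_{l+1}$ on the spectrum of $E_l$. Define $\eta_l>0$ by $5\eta_l^4k_l=\Omega$. There are at most $K^3$ such numbers. They lie in $[\nu,K^{1/4}\nu]$ and are separated by at least $K^{-3}\nu$. Set
\[
\widehat{n_l}(\xi)=-\frac{2N^{-11/2}\widehat{E_l}(\xi)}{3\eta_l^4(i\xi)^3\widehat\vartheta(5\eta_l^4\xi)},\qquad
p_l=\chi(x/K^4)+\tfrac12n_l,\qquad
P=e^{-t\px^5}\sum_lp_l\cos(\eta_lx).
\]
We have $|\widehat{n_l}|\lessapprox1$, and each $\xi$ derivative costs at most $K^3$. So $n_l$ is negligible for $|x|\ge K^4$. Hence $p_l^2$ equals $n_l$ plus terms concentrated at frequencies near $0$ and $\pm2k_l$, where $\widehat\vartheta(5\eta_l^4\xi)$ is negligible. It follows that, up to a negligible error,
\begin{equation}\label{deposit}
-\frac32\sum_l\eta_l^4\,\px^3\int\vartheta(t)\,p_l^2(x-5\eta_l^4t)\,dt=N^{-11/2}E .
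\end{equation}

\smallskip
\emph{Step 2: construction.} Let $\varrho_R=\varrho(x/R)$. We solve approximately
\begin{equation}\label{Psi}
(\partial_t+\px^5)\Psi=\mathcal F:=-\px^2\big(\varrho_R(2V\Psi_x+\Psi_x^2)\big),\qquad\Psi=\sum\Psi_ne^{in\theta}.
\end{equation}
Here the $\Psi_n$ are polynomials in two formal variables $\mu,\sigma$, taken modulo $\mu^J$ and $\sigma^2$, with $J=\lceil\gamma\rceil$. We say that such a polynomial is $\cO(\rho)$ if its coefficients of $\mu^k$ and $\mu^k\sigma$ are sums of terms $c(t,x)e^{i\eta x}$, where $\eta$ runs over the sums of $k$ of the numbers $\pm\eta_l$, and
\begin{equation}\label{class}
|\px^i\partial_t^jc|\lessapprox_{i,j,m}\rho\,K^i(K\nu)^{5j}\jb{x/R'}^{-m},\qquad R'=K^5\nu^4\tau .
\end{equation}
The implicit power of $K$ must not depend on $i,j,m$. For amplitudes of the modes $n=\pm1$ we require \eqref{class} only on $x\le4R$. Sizes multiply under products. The operator $\px$ costs $\nu$, but it preserves the size of a term with $\eta=0$. Sizes are also preserved by $e^{-t\px^5}$ for $|t|\le2\tau$, since the group velocities are $O(K\nu^4)$. Finally they are preserved by $\px^{-1}:=\int_{-\infty}^x$, which replaces $c$ by $\int_0^\infty c(t,x-x')e^{-i\eta x'}dx'$.

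Let $L_n=\partial_t-inN^5+(\px+inN)^5$. Start from $\Psi=0$ and iterate as follows.
\begin{itemize}
\item For $|n|\ge2$, add $(\mathcal F_n-L_n\Psi_n)/(i(n^5-n)N^5)$ to $\Psi_n$.
\item For $n=\pm1$, add $(5N^4)^{-1}\px^{-1}(\mathcal F_n-L_n\Psi_n)$ to $\Psi_n$.
\item Replace $\Psi_0$ by the solution of $L_0\Psi_0=\mathcal F_0$ whose part free of $\sigma$ equals $F+\mu P(\tau)$ at $t=\tau$, and with $\dot\Psi_0(-\tau)=0$.
\end{itemize}
These operations multiply the size of $\mathcal F_n$ by $N^{-5}$, $N^{-4}$ and $\nu^{-4}$, respectively. They therefore preserve the bounds
\begin{equation}\label{sizes}
\Psi_0=\cO(1),\qquad\Psi_{\pm1}=\cO(\nu N^{-5/2}),\qquad\Psi_n=\cO(\nu N^{-5})\quad(|n|\ge2).
\end{equation}
Measure differences of iterates in the units \eqref{sizes}. The remainders in $L_n$ gain $\nu/N$ or $\nu^5/N^4$. The nonlinear terms gain at least $N^{-3/8}$, with three exceptions where there is neither gain nor loss. These are the dependence of $\Psi_{\pm1}$ on $\Psi_0$, that of the higher modes on $\Psi_0,\Psi_{\pm1}$, and that of a coefficient of $\Psi_0$ on coefficients of lower degree in $\mu$. (A coefficient of the same degree is multiplied by a factor with $\eta=0$, which gains $\nu^{-1}$.) The exceptions form a strictly triangular system. So after $j_0=j_0(\gamma)$ steps, \eqref{Psi} holds up to $\cO(N^{-2\gamma})$. We stop there.

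\smallskip
\emph{Step 3: terms that leave no trace.} Each of the following statements is proved by induction over the iterates.

(a) The modes $n\ne0$ are negligible for $|t|\ge S$, and $\dot\Psi$ is negligible for $t\le-S$. This follows from the support of $V$, because the first two operations are local in time.

(b) The coefficient of $\mu^0\sigma$ is negligible for $t\ge S$. Indeed, on the coefficient of $\mu^0\sigma^0$ a time derivative costs only $\Omega/K$. The coefficient of $\mu^0\sigma$ has the form $e^{i\Omega t}c_++e^{-i\Omega t}c_-$, where $c_\pm$ obey the same derivative bounds and are negligible for $|t|\ge S$. The Duhamel integral preserves this form. On such a source it agrees to every order with the series $\sum_k(\pm i\Omega)^{-k-1}(-L_0)^k$, which is local and gains $K^{-1}$ at each term.

(c) Consider the terms of degree at most $2$ in $\mu$ in the $j$th iterate, and let $\tau_j=K^{20j}\nu^{-4}$. For $t\ge-S$ they are negligible on $x\le-K^{20j-14}$. Those with $\eta\ne0$ are also negligible on $x\le4R$ for $t\ge\tau_j$. This is clear for the free waves in the first iterate. For the induction, a source term with $\eta\ne0$ has a factor with $\eta\ne0$. Because of $\varrho_R$, it is negligible everywhere after time $\tau_j$. Since $|\eta|\ge K^{-3}\nu$, its group velocities lie between $K^{-12}\nu^4$ and $CK\nu^4$. The backward Duhamel integral thus vanishes after $\tau_j$ and moves left by at most $CK^{20j+1}$. The forward integral moves right and has left $x\le4R$ by time $\tau_{j+1}$. Terms with $\eta=0$ move by less than $1$.

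Write $[\,\cdot\,]$ for the term with $\eta=0$, and let $\Pi$ be the coefficient of $\mu^2\sigma$ in $\Psi_0$. We have shown that on $x\le R$, up to negligible errors,
\begin{equation}\label{final}
\Psi(\tau)=F+\mu^2\sigma[\Pi](\tau)+\text{terms of size $\cO(1)$ divisible by $\mu^3\sigma$}.
\end{equation}

\smallskip
\emph{Step 4: the equation of the zero mode.} Let
\[
g=\px\Psi_0,\qquad\tilde g=\varrho_Rg,\qquad U=V_1+(iN+\px)\Psi_1,\qquad\mathcal L=L_1+2(iN+\px)^3\tilde g .
\]
By \eqref{Psi} and \eqref{sizes}, $\mathcal LU=L_1V_1+\cO(1)$. The equation $\px^5f+2\px^3(\tilde gf)=k^5f$ has a formal solution with $f_x/f=k+\sum_{j\ge1}a_jk^{-j}$. The $a_j$ are real differential polynomials in $\tilde g$ of weight $j+1$, where $\tilde g$ has weight $2$ and $\px$ has weight $1$. Comparing the coefficients of $k^3$ and $k^2$ gives
\[
a_1=-\tfrac25\tilde g,\qquad a_2=-\tfrac25\px\tilde g .
\]
Since $g=\px\Psi_0$ and $\Psi_0=\cO(1)$, we have $a_j=\cO(\nu^j)$ and $\px^{-1}a_j=\cO(\nu^{j-1})$. Put
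\[
\Theta=\sum_{j=1}^5(iN)^{-j}\px^{-1}a_j-\frac1{5iN^5}\px^{-2}\partial_ta_1=\cO(N^{-1}).
\]
The last term cancels the leading part of $\partial_t\Theta$, and so $\mathcal Le^\Theta=\cO(\nu^6N^{-2})=\cO(N^{7/4})$. Using the derivative bounds for $V_1$, we get $\mathcal L(U-V_1e^\Theta)=\cO(N^{5/4})$. As in Step 2, $(5N^4)^{-1}\px^{-1}\mathcal L$ differs from the identity by an operator that gains $N^{-3/8}$. Hence
\begin{equation}\label{U}
U=V_1e^\Theta+\cO(N^{-11/4}).
\end{equation}
Only $j=2,4$ contribute to $\re\Theta$, so $2\re\Theta=\frac45N^{-2}\tilde g+\cO(N^{-17/8})$. Since $\px$ costs only $\ep N$ on $V_1$, it follows that
\[
2|U|^2-2|V_1|^2=\fm(t)\tilde g+\cO(N^{-25/8}).
\]
The contributions of $V_0$ and of the higher modes are smaller than this error. We obtain
\begin{equation}\label{eff}
L_0\Psi_0=-\px^2\big(\varrho_Rg^2+\fm(t)\varrho_R^2g+\cO(N^{-25/8})\big)+\cO(N^{-2\gamma}).
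\end{equation}

\smallskip
\emph{Step 5: computation of $[\Pi]$.} Let $g_k$ and $\dot g_k$ be the coefficients of $\mu^k$ and $\mu^k\sigma$ in $g$. Since $|\fm|,|\dot\fm|\lessapprox N^{-3}$, Duhamel's formula for \eqref{eff} gives
\[
g_0=F_x+\cO(\tau),\quad\dot g_0=\cO(\tau N^{-3}),\quad g_1=P_x+\cO(1),\quad[g_2]=\cO(\tau\nu^2).
\]
Moreover, $g_1=\cO(\tau)$ for $x\ge R/2$ and $|t|\le S$. Indeed, $P$ is negligible there. The only source term that could contribute more than $\cO(\tau)$ is $\px^3(F_xg_1)$. It is concentrated in $|x|\le K$, and the backward Duhamel integral moves it to the left.

Let $Y=\dot g_1+\vartheta\px^3g_1$. In the equation for $Y$ the terms containing $\dot\fm$ cancel up to $(1-\varrho_R^2)\dot\fm g_1$, which we have just bounded. Thus
\[
L_0Y=-\px^3\big((2\varrho_Rg_0+\fm\varrho_R^2)Y+2\vartheta\{\px^3(\varrho_Rg_0g_1)-\varrho_Rg_0\px^3g_1\}+\cO(N^{-25/8})\big)+\cO(N^{-\gamma}),
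\]
with $\fm$ evaluated at $\sigma=0$ and $Y(-\tau)=0$. The term with $\vartheta$ is $\cO(N^{-11/2}\nu^3)=\cO(N^{-29/8})$. The term with $Y$ is absorbed, because $\tau\nu^3\lessapprox\nu^{-1}$. So $Y=\cO(\nu^{-1}N^{-25/8})$. The identity $-2ff_{xxx}=3\px(f_x^2)-\px^3(f^2)$ now gives
\[
[2\varrho_Rg_1\dot g_1]=3\vartheta\,\px[P_{xx}^2]+\cO(N^{-25/8}).
\]
In the $\eta=0$ part of the coefficient of $\mu^2\sigma$ in \eqref{eff}, the terms containing $[\dot g_2]$ are absorbed, with a gain $\tau$. All other terms are $\cO(N^{-25/8})$. Also
\[
[P_{xx}^2]=\tfrac12\sum_l\eta_l^4p_l^2(x-5\eta_l^4t)+\cO(\nu^3),
\]
and on terms with $\eta=0$ the free flow is the identity up to a relative error $\cO(\tau)$. By \eqref{deposit},
\begin{equation}\label{Pi}
[\Pi](\tau)=N^{-11/2}E+\cO(N^{-11/2-1/8}).
\end{equation}

\smallskip
\emph{Step 6: conclusion.} Substitute $\mu=N^{-10}$ and the value of $\sigma$, and multiply $\Psi_{\pm1}$ by $\varrho(x/2R)$. The modes $|n|\ge2$ already vanish for $x\ge2R$. Properties (1) and (3) follow from \eqref{sizes}, Step 3(a), and the fact that the part of $\Psi_0$ free of $\mu$ is $F+\cO(\tau)$. Property (4) follows from \eqref{final} and \eqref{Pi}, since $\Phi(\tau)$ and $\Xi(\tau)$ vanish on $x\le N$.

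For (2), put into $r_1$ the errors from Lemma~\ref{train} and Step 2, and the terms divisible by $\mu^J$ or $\sigma^2$. The remainder $r_2$ consists of the commutator with the last cutoff and of $\px^2((1-\varrho_R)(2V\Psi_x+\Psi_x^2))$. Its terms containing $\mu$ are $O(N^{-7})$. On $x\ge R$, the parts free of $\mu$ satisfy $\Psi_0=\cO(\tau)$ and $\Theta=\cO(N^{-3})$, and hence $\Psi_{\pm1}=\cO(N^{-15/4})$ by \eqref{U}. So the amplitudes of $r_2$ are $\cO(N^{1/4})$.
\end{proof}

We next continue $\Psi$ back to time $-t_0$. Let $\psi$ solve
\[
\partial_t\psi+\px^5\psi+\px^2(\psi_x^2+2\px\Phi_0\,\psi_x)=0,\qquad\psi(-\tau)=\Psi(-\tau)|_{\sigma=0}.
\]

\begin{lemma}\label{back}
The function $\psi$ exists on $[-t_0,-\tau]$, with $\|\psi\|_{H^{10}}\le K^{1/5}$ and $\|\psi\|_{H^j}\lessapprox_jN^{2j/3}$. It is negligible on $|x|\ge N^4|t|$.
\end{lemma}

\begin{proof}
Rescale the frequencies by $N_-^{-3}$. The data become small in $H^{10}$, the potential $\px\Phi_0$ is small with all its derivatives, and the time interval has length less than $1$. The classical energy method \cite{Ponce,Kwon} then gives existence and $\|\psi(t)\|_{H^j}\lesssim_j\|\psi(-\tau)\|_{H^j}$ for $j\ge10$. Here the modified energy is
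\[
\|\psi\|^2+\|\px^j\psi\|^2+d_j\int\px(\psi+\Phi_0)(\px^{j-1}\psi)^2,
\]
with $d_j$ chosen to cancel $\int\px^2(\psi+\Phi_0)(\px^{j+1}\psi)^2$. Scaling back gives the Sobolev bounds.

Fix $t$, and let $X=N^3|t|$ and $w=\jb{x/X}$. Note that $|\px^2\Phi_0|\le(Xw)^{-1}$. On $[t,-\tau]$, integration by parts and interpolation give
\[
\Big|\frac d{dt'}\|w^m\psi\|^2\Big|\lessapprox_m\frac1X\sum_{j\le2}\|w^{m-\frac12}\px^j\psi\|^2
\lesssim_m\frac1X\|w^m\psi\|^{2-\frac1m}\|\psi\|_{H^{4m}}^{\frac1m}.
\]
So $\|w^m\psi\|^{1/m}$ changes by $\lessapprox N^{8/3}|t|/X=N^{-1/3}$. Hence $\|w^m\psi(t)\|\lessapprox_m1$ for every $m$, which proves the last claim.
\end{proof}

\subsection{Modified energy}
On $[-t_0,-\tau]$ put $\phi_{ap}=\Phi+\sigma\Xi+\psi$. The strip $|y|\le2$ lies in $x\le-4N^4|t|$, where $\psi$ is negligible. So $r=\cR(\phi_{ap})$ satisfies
\[
\|r(t)\|_{H^2}\le\mathfrak e(t):=\sigma_*^2N^Ce^{\lambda t}.
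\]
The next lemma says that no error grows faster than $\Xi$. It is essential that we obtain exactly the rate $\lambda$.

\begin{lemma}\label{stab}
Let $\phi$ be a solution and let $z=\phi-\phi_{ap}$. If $\|z(-t_0)\|_{H^2}\le\sigma_*^2e^{-\lambda t_0}$, then $\|z(-\tau)\|_{H^2}\le\sigma_*^2N^C$.
\end{lemma}

\begin{proof}
Let $G=\px\phi_{ap}$, so that
\[
\partial_tz+\px^5z+\px^2(2Gz_x+z_x^2)=-r,\qquad\partial_tG+\px^5G+\px^3(G^2)=r_x .
\]
We argue under the bootstrap assumption $\|z\|_{H^2}\le\sigma_*^{3/2}e^{\lambda t}$. Then the contributions of $r$ and of $\px^2(z_x^2)$ to the $L^2$ estimate below are $O(\mathfrak e\|z\|)$, after enlarging $C$. We omit them. Fourier integrals are taken over the hyperplane where the frequencies sum to zero, normalized so that the symbol $1$ gives the integral of the product.

\emph{First correction.} We have $\frac d{dt}\|z\|^2=2\int G_xz_x^2$. Let $M=K^{1/8}$ and
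\[
\mathcal E_1=\int\mathfrak b\,\widehat G(\xi_0)\widehat z(\xi_1)\widehat z(\xi_2),\qquad
\mathfrak b(\xi_0,\xi_1,\xi_2)=-\frac{4/5}{\xi_0^2+\xi_1^2+\xi_2^2+M^2\chi(\xi_0/M)} .
\]
Since $\|\widehat G\|_{L^1}\lesssim K^{1/5}$, we have $|\mathcal E_1|\lesssim K^{-1/20}\|z\|^2$. By \eqref{res}, the cubic terms in $\frac d{dt}(\|z\|^2+\mathcal E_1)$ cancel up to a symbol $O(M^3)$, which contributes $O(K^{3/5})\|z\|^2$. The quartic terms are $\int q\,\widehat G(\eta_1)\widehat G(\eta_2)\widehat z(\xi_1)\widehat z(\xi_2)$, where $q$ is the symmetrization, in $(\eta_1,\eta_2)$ and in $(\xi_1,\xi_2)$, of
\begin{equation}\label{q}
i(\eta_1+\eta_2)^3\,\mathfrak b(\eta_1+\eta_2,\xi_1,\xi_2)+4i\xi_1(\eta_2+\xi_1)^2\,\mathfrak b(\eta_1,\eta_2+\xi_1,\xi_2).
\end{equation}
For large $\xi_1$ the leading term $-\frac85i\xi_1$ is reduced by symmetrization to a multiple of $\eta_1+\eta_2$. Hence $q$ and all its derivatives are $O(M+|\eta_1|+|\eta_2|)$.

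Write $G=G_++\overline{G_+}+\psi_x+G_*$, where $G_+$ is the part of $\px(\Phi_1e^{i\theta})$ with $|\eta-N|\le1/N$. The discarded part is negligible, and
\[
\|\widehat{G_+}\|_{L^1}\lessapprox N^{-1/2},\qquad N\|G_+\|_{L^\infty}^2\le K+K^{1/2},\qquad\|\jb{\eta/N}\widehat{G_*}\|_{L^1}\lessapprox N^{-3}.
\]
We consider the possible pairs of factors.
\begin{itemize}
\item Pairs containing $G_*$, and the pair $\psi_x,\psi_x$, contribute $O(K^{3/5})\|z\|^2$.
\item The pair $G_+,\psi_x$ and its conjugate are negligible. Indeed, these functions are concentrated at distance more than $N$ from each other, and $q$ is smooth in $\eta_1$ at unit scale, uniformly in $\xi_1$.
\item For $G_+,\overline{G_+}$ we may replace $(\eta_1,\eta_2)$ by $(N,-N)$ in $q$, at a cost $O(\|z\|^2)$. There $q$ vanishes, because it is odd and symmetric.
\end{itemize}
It remains to treat the pair $G_+,G_+$ and its conjugate. Consider first the region $|\xi_1+N|,|\xi_2+N|\le N^{1/2}$. There \eqref{q} gives $q=-\frac{16}{15}iN+O(N^{1/2})$. Let $z_-$ be the part of $z$ with these frequencies. Since $z$ is real, $\|z_-\|^2\le\frac12\|z\|^2$. So this region and its conjugate contribute at most
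\[
\tfrac{32}{15}N\Big|\int G_+^2z_-^2\Big|+\|z\|^2\le(2\lambda+CK^{1/2})\|z\|^2 .
\]

\emph{Second correction.} In the complementary region we have $|\xi_1-\xi_2|\ge N^{1/2}$ and $\xi_1+\xi_2=-2N+O(1/N)$. There $\mathcal D=2N^5+\xi_1^5+\xi_2^5$ satisfies $|\mathcal D|\gtrsim(N+|\xi_1|)^4$. Integrating over this region, put
\[
\mathcal E_2=2\re\int\frac q{i\mathcal D}\,\widehat{G_+}(\eta_1)\widehat{G_+}(\eta_2)\widehat z(\xi_1)\widehat z(\xi_2).
\]
Then $|\mathcal E_2|\lessapprox N^{-4}\|z\|^2$, and its time derivative cancels the remaining term. The new terms come from $(\partial_t+iN^5)G_+$ and from $\px^2(Gz_x)$. Each costs a factor $\lessapprox N^3$, so they are $O(\|z\|^2)$.

Thus $\mathcal E=\|z\|^2+\mathcal E_1+\mathcal E_2=(1+O(K^{-1/20}))\|z\|^2$ satisfies
\[
\frac d{dt}\mathcal E\le(2\lambda+CK^{19/20})\mathcal E+C\mathfrak e\,\mathcal E^{1/2}.
\]
Since $K^{19/20}t_0\le1$, Gronwall's inequality gives $\|z(t)\|\lesssim\mathfrak e(t)$. Finally, the Hamiltonian structure gives
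\[
\frac d{dt}\int\Big(z_{xx}^2-2Gz_x^2-\tfrac23z_x^3\Big)=-2\int G_tz_x^2+O(N^C\|r\|_{H^2}\|z\|_{H^2}).
\]
Together with $\|z_x\|^2\le\|z\|\|z_{xx}\|$, this yields $\|z(t)\|_{H^2}\le N^C\mathfrak e(t)$. For large $\gamma$ this closes the bootstrap.
\end{proof}

\subsection{Proof of Proposition~\ref{step}}
Let $(F_+,E_+)$ be the $N$-admissible pair given by
\[
f_1=1_{|x|\le N^5}(\Phi+\psi)(-t_0),\qquad f_2=e^{\lambda t_0}\Xi(-t_0).
\]
The cutoffs in space and frequency change these functions negligibly. For $f_2$ this holds because its spectrum is concentrated near the points $nN\pm\kappa\ep N$. We have $\|f_2\|\lessapprox N^{-3/4}$ and
\[
\|\Phi(-t_0)\|_{H^{s+1}}\lessapprox N^{s+1/4},\qquad\|\psi(-t_0)-F\|_{H^1}\lesssim t_0K^{2/5}+N^{-2}.
\]
So $\|f_1\|\le1$ and $\|F_+-F\|_{H^{s+1}}\le K^{-1/2}$ when $A$ is large. This is the only place where $s<-\frac14$ is used.

Let $\phi(-t_0)\in\mathcal B_N^j(F_+,E_+)$ and $\sigma=j\sigma_*$. The radius of this ball is $\sigma_*e^{-\lambda t_0}N^{-A/10}$, so Lemma~\ref{stab} applies. At time $-\tau$, therefore, $\phi$ is within $\sigma_*^2N^C$ in $H^2$ of the function $\phi_{ap}$ of Lemma~\ref{transfer}. Extend that function to $\tau\le t\le N^{-2}$ as $\Phi+\sigma\Xi+\Psi(\tau)$. On this interval its residual is $\lessapprox1$ in $H^2$.

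Let $\phi^*$ be the solution with $\phi^*(-\tau)=\phi_{ap}(-\tau)$. By Lemma~\ref{lip}, $\|\phi-\phi^*\|_{H^2}\le\sigma_*^2N^C$ up to time $N^{-2}$. To compare $\phi^*$ with $\phi_{ap}$, partition time into steps of length $\Delta$, and consider the solutions issued from $\phi_{ap}$ at the partition points. At its starting time, each differs from the preceding one by $\Delta\,\cR(\phi_{ap})+O(\Delta^2)$. Apply Lemma~\ref{lip} to each increment, sum, and let $\Delta\to0$. This gives
\begin{equation}\label{zone}
\|(\phi-\phi_{ap})(N^{-2})\|_{H^2}\lessapprox\tau N^{9/4}+N^{-3/4}\lessapprox N^{-1/4}.
\end{equation}

By the conservation laws, all these solutions satisfy the hypothesis of Lemma~\ref{right} with $\beta=N^{4/9}$, and $\beta^4N^{-2}\ll1$. On $[-\tau,\tau]$ we may therefore treat the increments $\Delta\,r_2$ by Lemma~\ref{right} instead. Their effect on $x\le R/2$ is exponentially small, so
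\[
\|(\phi^*-\phi_{ap})(\tau)\|_{L^2(x\le R/2)}\le\sigma_*^2N^C .
\]
Interpolation with the $H^8$ bounds gives $\|\varrho(8x/R)(\phi-\phi_{ap})(\tau)\|_{H^2}\le\sigma_*^{3/2}N^C$. For large $\gamma$, Lemma~\ref{transfer}(4) now shows that
\[
\phi^-(\tau):=\varrho(8x/R)\phi(\tau)\in\mathcal B_{N_-}^j(F,E).
\]

It remains to show that the discarded part does not come back. Lemma~\ref{right} with $\beta=N^{4/9}$ gives
\begin{equation}\label{short}
\|e^{-\beta(x-R/9)}(\phi-\phi^-)(t)\|\le1,\qquad\tau\le t\le N^{-2}.
\end{equation}
Let $\phi^\sharp$ be the solution equal to $\varrho(x/N^2)\phi$ at time $N^{-2}$. Since $\beta^4\ll N^2$, the same lemma gives $\|\phi-\phi^\sharp\|_{L^2(x\le1)}\le e^{-N}$ for $N^{-2}\le t\le2$.

At time $N^{-2}$ the strip $|y|\le2$ lies in $x\ge4N^2$. By \eqref{zone} and the conservation laws, both $\phi^\sharp$ and $\phi^-$ are therefore $O(1)$ in $L^2$ and $O(N_-^4)$ in $H^2$. So Lemma~\ref{right} applies to this pair with $\beta'=N_-^2$. By \eqref{short},
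\[
\|e^{-\beta'(x-R/9)}(\phi^\sharp-\phi^-)(N^{-2})\|\lesssim1 .
\]
Since $\beta'^4\ll R$, we conclude that $\|\phi^\sharp-\phi^-\|_{L^2(x\le1)}\le e^{-R}$ for $N^{-2}\le t\le2$. Together with \eqref{short}, this proves Proposition~\ref{step}, and hence Theorem~\ref{ill}. \qed

\end{document}
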